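\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Hor}{\mathcal{H}}
\newcommand{\Core}{\mathcal{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{\bf Stable blow-up profile for semilinear heat equations with a hypoelliptic diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every H\"ormander operator $L$ and every $p>1$, we exhibit an open set of solutions of $\pa_tu=Lu+|u|^{p-1}u$ which blow up at a single point, and we find their profile. This covers the Heisenberg group, all Carnot groups, and the Grushin and Kolmogorov operators. In the directions of the diffusion, the profile is universal and has a logarithmic correction. In the other directions, it has no logarithm and depends on a free quadratic form. The proof traps the derivatives of $u^{1-p}$ in a shrinking set. Brouwer's theorem then allows us to prescribe the blow-up point and the quadratic form.
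\end{abstract}

\section{Introduction}

We study singularity formation for the equation
\begin{equation}\label{eq}
\pa_tu=Lu+|u|^{p-1}u,\qquad L=\sum_{j=1}^mX_j^2+X_0,
\end{equation}
where $p>1$ and $X_0,\dots,X_m$ are smooth real vector fields on an open set $\Omega\subset\R^N$. Our only assumption is the parabolic H\"ormander condition:
\begin{center}
the Lie algebra generated by $X_1,\dots,X_m$ and $X_0-\pa_t$ has rank $N+1$ everywhere.
\end{center}
Examples are the sub-Laplacian of a Carnot group, the Grushin operator $\pa_1^2+x_1^2\pa_2^2$, and the Kolmogorov operator $\pa_1^2-x_1\pa_2$ of kinetic theory.

Let $P_t$ be the semigroup of the diffusion generated by $L$ and killed when it leaves $\Omega$. For $u_0\in L^\infty(\Omega)$, the equation
\[
u(t)=P_tu_0+\int_0^tP_{t-s}\big(|u|^{p-1}u\big)(s)\,ds
\]
has a unique maximal solution, which depends continuously on $u_0$ in $L^\infty$. If its existence time $T$ is finite, then $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$. A point near which $u$ is unbounded is called a blow-up point.

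\bigskip

When $L=\Delta$, the shape of the singularity has been studied in depth, see \cite{GK85,HV93,Vel92} and the book \cite{QS19}. Bricmont and Kupiainen \cite{BK94} and Merle and Zaag \cite{MZ97} constructed solutions with a single blow-up point $\hat x$ such that
\begin{equation}\label{classical}
u(x,t)\sim\Big[(p-1)\Big(T-t+\frac{p-1}{4p}\,\frac{|x-\hat x|^2}{|\log(T-t)|}\Big)\Big]^{-\frac1{p-1}}
\end{equation}
for $|x-\hat x|^2\le K(T-t)|\log(T-t)|$, and this behavior is stable \cite{MZ97}. See Bressan \cite{Bre92} for the exponential source, and Hou, Nguyen and Wang \cite{HNW24} for a proof by weighted energy estimates. Anisotropic profiles were obtained by Merle, Rapha\"el and Szeftel \cite{MRS20} for a supercritical heat equation, and by Collot, Ghoul and Masmoudi \cite{CGM22} for the Burgers equation with transverse viscosity.

\medskip

When $L$ is not elliptic, the available results are of two kinds:

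\medskip
\textit{(A) Fujita exponents and blow-up criteria}, on the Heisenberg group, on Lie groups and in more general spaces \cite{Zha98,Pas98,PV00,RY22,MP26}.

\medskip
\textit{(B) Estimates of the lifespan}, on the Heisenberg group \cite{GP21} and, very recently, for all homogeneous sums of squares \cite{RT26}.

\medskip
These results say whether and when blow-up occurs. To our knowledge, neither a blow-up profile nor the existence of single-point blow-up was known, even on the Heisenberg group. The Euclidean tools are missing there. In similarity variables, the linearized operator is not self-adjoint, and the Giga--Kohn energy has no known counterpart. For a general $L$, there is no scaling at all.

\medskip

In this paper, we find a stable profile for every $L$ and every $p>1$. Introduce the horizontal space and its norm,
\[
\Hor_x=\operatorname{span}\{X_1(x),\dots,X_m(x)\},\qquad |y|_x^2=\min\Big\{\sum c_j^2:\ y=\sum c_jX_j(x)\Big\}.
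\]
The dimension of $\Hor_x$ may depend on $x$. Let $\phi\in L^\infty(\Omega)$ be smooth near some $x_0\in\Omega$, with
\begin{equation}\label{phi}
\phi(x_0)=1,\qquad D^2\phi(x_0)<0,\qquad \sup_{|x-x_0|\ge\rho}|\phi(x)|<1\ \mbox{ for all }\rho>0 .
\end{equation}

\begin{theorem}[Stable single-point blow-up and its profile]\label{th1}
There exist $\lambda_0,\beta>0$ such that the following holds whenever $\lambda\ge\lambda_0$ and $\|u_0-\lambda\phi\|_{L^\infty}\le\lambda^{-\beta}$.

\smallskip\noindent
(i) The solution $u$ blows up in finite time $T$ at a point $\hat x$, and stays bounded outside any neighborhood of $\hat x$. Moreover, $(p-1)\lambda^{p-1}T=1+O(\lambda^{1-p})$ and $|\hat x-x_0|^2=O(\lambda^{1-p})$.

\smallskip\noindent
(ii) Put $\xi=x-\hat x$, and let $\xi_h$ be its orthogonal projection on $\Hor_{\hat x}$. There is a quadratic form $Q\ge0$ with kernel exactly $\Hor_{\hat x}$ such that, as $(x,t)\to(\hat x,T)$,
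\begin{equation}\label{profile}
u(x,t)\sim\Big[(p-1)\Big(T-t+\frac{p-1}{4p}\,\frac{|\xi_h|_{\hat x}^2}{|\log(T-t+|\xi|^2)|}+Q(\xi)\Big)\Big]^{-\frac1{p-1}} .
\end{equation}
This form satisfies
\begin{equation}\label{Qest}
\lambda^{p-1}Q(\xi)=\big(1+O(\lambda^{-\frac{p-1}4})\big)\min_{y\in\Hor_{\hat x}}\tfrac12\big\langle-D^2\phi(x_0)(\xi+y),\xi+y\big\rangle .
\end{equation}
(iii) As $t\to T$,
\[
u(\hat x,t)=\big((p-1)(T-t)\big)^{-\frac1{p-1}}\Big(1+\frac{\dim\Hor_{\hat x}+o(1)}{2p\,|\log(T-t)|}\Big).
\]
For $x\ne\hat x$ near $\hat x$, $u(x,t)$ has a limit $u^*(x)$ as $t\to T$, and
\[
u^*(x)\sim\Big[\frac{(p-1)^2}{8p}\,\frac{|\xi_h|_{\hat x}^2}{|\log|\xi||}+(p-1)Q(\xi)\Big]^{-\frac1{p-1}}\quad\mbox{as }x\to\hat x .
\]
(iv) $T$ and $\hat x$ are continuous functions of $u_0\in L^\infty$. So is $Q$, among data with the same blow-up point.
\end{theorem}

The point and the form can be chosen in advance:

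\begin{theorem}[Prescribed point and profile]\label{th2}
Let $x_0\in\Omega$, and let $Q_0\ge0$ be a quadratic form with kernel exactly $\Hor_{x_0}$. For every small $\theta>0$, there is a nonnegative $u_0\in C_c^\infty(\Omega)$ whose solution blows up only at $\hat x=x_0$ and satisfies \eqref{profile} with $Q=\theta Q_0$.
\end{theorem}

\noindent\textbf{Remarks:}

\medskip
1) On the Heisenberg group, $X_1=\pa_1-\frac{x_2}2\pa_3$, $X_2=\pa_2+\frac{x_1}2\pa_3$ and $X_0=0$. For $\hat x=0$, \eqref{profile} reads
\[
u(x,t)\sim\Big[(p-1)\Big(T-t+\frac{p-1}{4p}\,\frac{x_1^2+x_2^2}{|\log(T-t+|x|^2)|}+c\,x_3^2\Big)\Big]^{-\frac1{p-1}} .
\]
The dilation $u\mapsto\mu^{2/(p-1)}u(\mu x_1,\mu x_2,\mu^2x_3,\mu^2t)$ multiplies $c$ by $\mu^2$, so every $c>0$ occurs. Thus, unlike \eqref{classical}, the stable profile is not universal.

\medskip
2) The profile does not follow the scaling of the equation. In the non-horizontal directions, the singular region always has width $\sqrt{T-t}$. Scaling would suggest $T-t$ on the Heisenberg group, and $(T-t)^{3/2}$ for the Kolmogorov operator.

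\medskip
3) Up to a constant factor, \eqref{phi} holds for a $C^2$-open and dense set of functions in $C_c^\infty(\Omega)$. Theorem \ref{th1} therefore describes all large multiples of a generic function. For $L=\Delta$, this is the small diffusion problem of \cite{FL87,Yag04,FI10}. Those works estimate the blow-up time, locate the blow-up set near the maxima of $\phi$, and describe $u^*$ away from these maxima. We obtain a single point and the profile at that point. We do not claim a classification of all blow-up solutions.

\bigskip

As in \cite{BK94,MZ97}, we trap the solution in a set which shrinks to the profile, but we use no spectral decomposition. We work with the classical unknown $u^{1-p}$ (see \cite{GV04}), and we treat the diffusion as a perturbation at the true blow-up scale, as in \cite{HNW24}. There are two steps:
\begin{itemize}
\item Derivatives of order three and four are damped. We control them by Bernstein's method, in the form due to Oleinik for degenerate operators \cite{OR73}.
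\item At each fixed $x$, the Hessian then obeys a matrix Riccati equation. Its inverse grows logarithmically, in proportion to the diffusion matrix, and is a neutral mode on the kernel of that matrix. As for the neutral mode in Nouaili and Zaag \cite{NZ15}, the error is integrable, so that this mode has a nonzero limit. This limit gives $Q$.
\end{itemize}
Section \ref{s2} sets up the variables. Section \ref{s3} proves that the solution is trapped. Theorems \ref{th1} and \ref{th2} are derived in Section \ref{s4}.

\section{Formulation of the problem}\label{s2}

We write $L=\tr(aD^2)+b\cdot\nabla$, where $a=\sigma\sigma^T$ and the columns of $\sigma$ are $X_1,\dots,X_m$. The range of $a(x)$ is $\Hor_x$, and $|y|_x^2=\langle a(x)^{-1}y,y\rangle$ on $\Hor_x$. We use three standard facts.
\begin{itemize}
\item $P_t$ is a positive semigroup with $P_t1\le1$, and
\begin{equation}\label{dynkin}
P_t\psi=\psi+\int_0^tP_sL\psi\,ds\qquad\mbox{for }\psi\in C_c^\infty(\Omega).
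\end{equation}
\item $P_t$ has a smooth transition density \cite{IK74}. For bounded $w_0$ and $F$, the function $w(t)=P_tw_0+\int_0^tP_{t-s}F(s)ds$ is continuous for $t>0$. It solves $\pa_tw=Lw+F$, $w(0)=w_0$, in the sense of distributions.
\item H\"ormander's estimate (\cite{Hor67}, \cite[Section 22.2]{Hor85}). For each open $\mathcal O\Subset\Omega\times\R$, there is $\eta>0$ with the following property. If $q\ge0$, $\chi,\chi'\in C_c^\infty(\mathcal O)$ and $\chi'=1$ near the support of $\chi$, then
\begin{equation}\label{subell}
\|\chi w\|_{H^{q+\eta}}\le C\big(\|\chi'(\pa_t-L)w\|_{H^q}+\|\chi'w\|_{L^2}\big)
\end{equation}
whenever the right-hand side is finite.
\end{itemize}

After an affine change of coordinates, $x_0=0$ and $g_0=\phi^{1-p}$ satisfies $D^2g_0(0)=I$. This change moves $\xi_h$ by $O(Q(\xi)^{1/2})$, which does not affect \eqref{profile}. We fix $r>0$ such that $\overline{B_{3r}}\subset\Omega$, $\phi$ is smooth and positive near $\overline{B_{3r}}$, and
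\begin{equation}\label{g0}
0.9\,I\le D^2g_0\le1.1\,I\quad\mbox{on }B_{3r}.
\end{equation}
Setting $\ep=\lambda^{1-p}/(p-1)$ and $u(x,t)=\lambda v(x,t/\ep)$, we get
\begin{equation}\label{eqv}
\pa_tv=\ep Lv+f(v),\qquad f(v)=\frac{|v|^{p-1}v}{p-1},\qquad \|v(0)-\phi\|_{L^\infty}\le\ep^k .
\end{equation}
The integer $k$ is fixed in Section \ref{s32}, and $\beta=(p-1)k$. From now on, $T$ is the existence time of $v$. Where $v>0$, the function $g=v^{1-p}$ solves
\begin{equation}\label{eqg}
\pa_tg=-1+\ep\Big(Lg-\kappa\frac{\langle a\nabla g,\nabla g\rangle}{g}\Big),\qquad\kappa=\frac p{p-1}.
\end{equation}
For $\ep=0$, the solution is $h(x,t)=g_0(x)-t$. Given a small $\delta>0$, we introduce
\[
\Core_j=\{(x,t):\ |x|\le r,\ 0<t\le1+\delta,\ h(x,t)\le j\delta\}.
\]
We call $\Core_1$ the \emph{core}, and the part of $\Core_{20}$ where $h\ge\delta$ the \emph{band}. By \eqref{g0},
\begin{equation}\label{geom}
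0.45|x|^2\le h+\delta\quad\mbox{on }\Core_{20}.
\end{equation}
We choose $\delta$ small, then $\ep$ small depending on $\delta$. Constants $C$ depend on neither of them, and constants $C_\delta$ may depend on $\delta$.

\medskip

Let us explain the natural scale. If we differentiate \eqref{eqg} twice and keep only the main term, the Hessian $A=D^2g$ satisfies $\pa_tA\approx-2\kappa\ep AaA/g$. Since $\pa_tg\approx-1$, we expect $A^{-1}\approx I+2\kappa\ep\log(1/g)\,a$. This leads us to define, for $0<\gamma<1$,
\[
\ell(\gamma)=\log\frac1\gamma,\quad M(x,\gamma)=I+2\kappa\ep\ell(\gamma)a(x),\quad\nu(\gamma)=\frac{\ep}{1+\ep\ell(\gamma)},\quad\omega(\gamma)=\gamma^{\frac14}+\nu(\gamma)^{\frac14}.
\]
Note that $\nu\le\ep$, that $\nu$ increases with $\gamma$, and that $M$ decreases with $\gamma$. Diagonalizing $a$, we see that
\begin{equation}\label{aM}
\ep a(x)\le C\nu(\gamma)M(x,\gamma)\quad\mbox{on }B_{3r}.
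\end{equation}

Consider a point $(x_1,t_1)$ with $|x_1|\le r$ and $0<g_1=g(x_1,t_1)\le21\delta$. Write $M_1,\ell_1,\nu_1,\omega_1$ for the values at $(x_1,g_1)$. We renormalize $g$ around this point:
\[
G(y,s)=\frac{g(x,t)}{g_1},\qquad x=x_1+g_1^{1/2}M_1^{1/2}y,\qquad t=t_1+g_1s .
\]
Then $G(0,0)=1$ and
\begin{equation}\label{eqG}
\pa_sG=-1+\tr(\tilde aD^2G)+\tilde b\cdot\nabla G-\kappa\frac{\langle\tilde a\nabla G,\nabla G\rangle}G,
\end{equation}
where $\tilde a=\tilde\sigma\tilde\sigma^T$, $\tilde\sigma=\ep^{1/2}M_1^{-1/2}\sigma(x)$ and $\tilde b=\ep g_1^{1/2}M_1^{-1/2}b(x)$.

Each $y$-derivative of a coefficient gains a factor $Cg_1^{1/2}(1+\ep\ell_1)^{1/2}$. Using also \eqref{aM} and $\ep=\nu_1(1+\ep\ell_1)$, we get for $|y|\le1$ and $1\le j\le4$
\begin{equation}\label{coef}
|\tilde\sigma|+|D^j\tilde\sigma|\le C\nu_1^{1/2},\qquad|\tilde a|\le C\nu_1,\qquad|D^j\tilde a|+|\tilde b|+|D^j\tilde b|\le C\nu_1g_1^{1/4}.
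\end{equation}
Moreover, $M_1\ge I$ and $\ell_1|x-x_1|\le C$, so that
\begin{equation}\label{comp}
(1-C\ep)M_1\le M(x,\gamma)\le(1+C\ep)M_1\qquad\mbox{for }|y|\le1,\ \ g_1/2\le\gamma\le5g_1 .
\end{equation}
The quantities we will control are
\[
H(x_1,t_1)=D^2G(0,0)=M_1^{1/2}D^2g\,M_1^{1/2},\qquad N_j(x_1,t_1)=|D^jG(0,0)|,
\]
where $|\cdot|$ is the Euclidean norm of tensors. We also set $E=(D^2g)^{-1}-M(x,g)$, so that $H^{-1}=I+M^{-1/2}EM^{-1/2}$.

\section{The trapping method in renormalized variables}\label{s3}

We first give the whole argument, relying on two lemmas. They are proved in Sections \ref{s32} and \ref{s33}.

\subsection{The proof without technical details}

\begin{definition}[The shrinking set]
Let $t_*\le\min(T,1+\delta)$. We say that $v$ is trapped on $(0,t_*)$ if, for $0<t<t_*$, we have $v>0$ and
\begin{equation}\label{A}
|g-h|\le\delta/10\quad\mbox{on }\overline{B_r},
\end{equation}
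and if, at every point of the core with $t<t_*$,
\begin{equation}\label{B}
N_1\le4,\qquad\tfrac12I\le H\le2I,\qquad N_3,N_4\le\omega(g).
\end{equation}
\end{definition}
These derivatives exist, because $v$ is smooth where it is positive (Lemma \ref{reg}). By \eqref{eqG} and \eqref{coef}, wherever \eqref{B} holds we have
\begin{equation}\label{gt}
|\pa_tg+1|\le C\nu(g)\le C\ep\le\tfrac12 .
\end{equation}
Our goal is the following:

\begin{prop}[The solution stays trapped]\label{trap}
If $\delta$ is small and $\ep$ is small depending on $\delta$, then $T\le1+C_\delta\ep$ and $v$ is trapped on $(0,T)$. Moreover, $|g-h|\le C_\delta\ep$ on $\overline{B_r}\times(0,T)$.
\end{prop}
We will improve \eqref{B} into
\begin{equation}\label{Bp}
N_1\le3,\qquad\|H^{-1}-I\|\le\tfrac14,\qquad N_3,N_4\le\tfrac45\omega(g).
\end{equation}
In the next two lemmas, $v$ is trapped on $(0,t_*)$ and all times are less than $t_*$.

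\begin{lemma}[Control outside the core]\label{out}
(i) $|v|\le C_\delta$ for $|x|>r$.\\
(ii) $|g-h|\le C_\delta\ep$ if $|x|\le r$ and $h\ge\delta$.\\
(iii) In the band, $|D^j(g-h)|\le C_\delta\ep$ for $j\le4$, $\|E\|\le\frac18$, and \eqref{Bp} holds.
\end{lemma}

\begin{lemma}[Dynamics in the core]\label{in}
The bounds \eqref{Bp} hold in the core. If $(x,t')\in\Core_1$, $t'\le t$ and $M=M(x,g(x,t))$, then
\begin{align}
N_1(x,t')&\le4\big(g(x,t)/g(x,t')\big)^{1/2}+C\nu(g(x,t')),\label{grad}\\
\big\|M^{-1/2}\big(E(x,t)-E(x,t')\big)M^{-1/2}\big\|&\le C\nu(g(x,t'))^{1/4}.\label{ric}
\end{align}
\end{lemma}

\noindent\textit{Proof of Proposition \ref{trap}}: By \eqref{dynkin} and Lemma \ref{off} below, $P_t\phi\to\phi$ uniformly on $\overline{B_r}$ as $t\to0$. The core has no point with $t<1-\delta$. Hence $v$ is trapped for short times. Let $(0,t_*)$ be the largest interval on which it is trapped.

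For fixed $x$, the point $(x,t)$ enters the core when $h=\delta$, and then stays in it. So Lemma \ref{out}(ii) and \eqref{gt} give $|g-h|\le C_\delta\ep$ on $\overline{B_r}\times(0,t_*)$. Since $g(0,t)>0$, it follows that $t_*\le1+C_\delta\ep<1+\delta$.

Suppose that $t_*<T$. Then $v$ is positive and smooth near $\overline{B_r}\times\{t_*\}$. By the two lemmas, \eqref{Bp} holds on $\Core_{20}$ up to time $t_*$. By continuity, \eqref{A} and \eqref{B} persist beyond $t_*$, a contradiction. $\blacksquare$

\subsection{Control outside the core}\label{s32}

We need two preliminary estimates.

\begin{lemma}[Off-diagonal decay]\label{off}
Let $j\ge1$ and $0<\varrho\le r/2$. Then $P_t\one_{B_{r/2}}(x)\le C(j)t^j$ for $|x|>r$, and $P_t\one_{\Omega\setminus B(x,\varrho)}(x)\le C(j,\varrho)t^j$ for $|x|\le2r$.
\end{lemma}
\textit{Proof}: If $\psi\in C_c^\infty(\Omega)$ is constant near $x$, iterating \eqref{dynkin} gives $|P_t\psi(x)-\psi(x)|\le t^j\|L^j\psi\|_{L^\infty}$. For the first bound, take $\psi\ge\one_{B_{r/2}}$ supported in $B_r$. For the second, take $0\le\psi\le\one_{B(x,\varrho)}$ equal to $1$ near $x$, and use $P_t1\le1$. $\blacksquare$

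\begin{lemma}[A rough derivative bound]\label{reg}
The function $v$ is smooth at the points where $t>0$ and $v>0$. There is an integer $k_0$, depending only on $L$ and $r$, with the following property. If $U=B(x_1,\varrho)\subset B_{3r}$, $\frac12\le t_1\le2$, $t_1<T$, and $1/K\le v\le K$ on $U\times(0,t_1]$, then
\[
\|v(t_1)\|_{C^5(B(x_1,\varrho/2))}\le C(K,\varrho)\,\ep^{-k_0}.
\]
\end{lemma}
\textit{Proof}: Choose $\tilde f\in C_c^\infty(0,\infty)$ equal to $f$ on $[1/K,K]$. After time $t_1$, replace $v$ by the solution of \eqref{eqv} with nonlinearity $\tilde f$ and data $\one_Uv(t_1)$. Then $w(x,t)=v(x,t/\ep)$ is bounded by $C(K)$ on $U\times(0,3\ep)$, and solves $(\pa_t-L)w=\ep^{-1}\tilde f(w)$ there in the sense of distributions.

Take cut-offs $\chi_j\in C_c^\infty(U)$ equal to $1$ on $B(x_1,\varrho/2)$, and $\theta_j\in C_c^\infty(0,3)$ equal to $1$ on $[\frac12,2]$, each equal to $1$ near the support of the next one. Put $w_j=\chi_j(x)\theta_j(t/\ep)w$. Where $\chi_j=1$,
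\[
(\pa_t-L)\big(\theta_{j+1}(t/\ep)w\big)=\ep^{-1}\big(\theta_{j+1}(t/\ep)\tilde f(w_j)+\theta_{j+1}'(t/\ep)w_j\big).
\]
We have $\|\tilde f(w_j)\|_{H^q}\le C\|w_j\|_{H^q}$, since $w_j$ is bounded \cite[Theorem 2.87]{BCD11}. Multiplication by $\theta_{j+1}(t/\ep)$ or $\theta'_{j+1}(t/\ep)$ costs at most $C\ep^{-q-1}$ in $H^q$. We apply \eqref{subell} in $B_{3r}\times(-1,4)$, with cut-offs independent of $\ep$, and get
\[
\|w_{j+1}\|_{H^{(j+1)\eta}}\le C\ep^{-j\eta-2}\|w_j\|_{H^{j\eta}} .
\]
Finitely many steps and Sobolev's embedding give the bound. It is uniform in $x_1$ by a finite covering. The same iteration, near any point where $v>0$, gives the smoothness. $\blacksquare$

\medskip
We now fix $k=4k_0+5$ in \eqref{eqv}.

\medskip
\noindent\textit{Proof of Lemma \ref{out}}: Let $|x|\le r$ and $s<t$. If $(x,s)$ is in the core, then $g(x,s)\ge(t-s)/2$ by \eqref{gt}. Otherwise $g(x,s)\ge0.9\delta$. In both cases,
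\begin{equation}\label{typeI}
|f(v(x,s))|\le C_\delta(t-s)^{-\kappa}.
\end{equation}

(i) Let $\mu=\sup_{|x|\ge r/2}|\phi|<1$, and take $\delta$ so small that $\mu^{1-p}\ge1+4\delta$. The function $\bar V(t)=(1+3\delta-t)^{-1/(p-1)}$ solves $\bar V'=f(\bar V)$, and $\bar V(0)>\mu$. By \eqref{A}, $0<v\le\bar V$ for $r/2\le|x|\le r$.

Put $n(t)=\sup_{|x|>r}|v(x,t)|$. In Duhamel's formula at a point $|x|>r$, the contribution of $B_{r/2}$ is at most $C_\delta\ep$, by \eqref{typeI} and Lemma \ref{off} with $j\ge\kappa$. Therefore
\[
n(t)\le\mu+C_\delta\ep+\int_0^tf(\max(n,\bar V))\,ds\le\bar V(0)+\int_0^tf(\max(n,\bar V))\,ds .
\]
Gronwall's lemma gives $n\le\bar V\le C_\delta$.

\medskip
(ii) Consider the regions
\[
\mathcal R=\{|x|\le2r,\ t\ge0,\ h\ge\delta/2\},\qquad\mathcal R'=\{|x|\le3r,\ t\ge0,\ h\ge\delta/4\}.
\]
On $\mathcal R'$, put $V=h^{-1/(p-1)}$ and $V_k=V+\sum_{j=1}^k\ep^jW_j$. We determine the $W_j$ by expanding \eqref{eqv} in powers of $\ep$, with $W_j(0)=0$. Each $W_j$ solves a linear ODE $\pa_tW_j=f'(V)W_j+F_j$, where $F_j$ is a smooth function of the previous terms and their derivatives. So the $W_j$ are smooth on $\mathcal R'$, and
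\[
|\pa_tV_k-\ep LV_k-f(V_k)|\le C_\delta\ep^k .
\]
We claim that
\begin{equation}\label{wkb}
|v-V_k|\le C_\delta\ep^k\quad\mbox{on }\mathcal R .
\end{equation}
Fix $\varrho\le r/2$ with $\varrho\sup_{B_{3r}}|\nabla g_0|\le\delta/4$, and let $(x_1,t_1)\in\mathcal R$. Then $B(x_1,\varrho)\times[0,t_1]\subset\mathcal R'$. On this set, $|v|\le C_\delta$ by (i) and \eqref{A}.

Take $\chi\in C_c^\infty(B(x_1,\varrho))$ equal to $1$ on $B(x_1,\varrho/2)$. Put $w=v-\chi V_k$ and $\Sigma=\Omega\setminus B(x_1,\varrho/2)$. By \eqref{dynkin}, $\chi V_k$ satisfies Duhamel's formula with source $(\pa_t-\ep L)(\chi V_k)$. Using (i) and \eqref{typeI} on $\Sigma$, we get for $t<t_1$
\[
|w(t)|\le P_{\ep t}|w(0)|+\int_0^tP_{\ep(t-s)}\big(C_\delta|w(s)|+F(s)\big)ds,
\]
where
\[
|w(0)|\le\ep^k+C\one_\Sigma,\qquad F(s)=C_\delta\big(\ep^k+(t_1-s)^{-\kappa}\one_\Sigma\big).
\]
Iterating this inequality yields
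\[
|w(t)|\le e^{C_\delta t}\Big(P_{\ep t}|w(0)|+\int_0^tP_{\ep(t-s)}F(s)\,ds\Big).
\]
At $x_1$, the right-hand side is at most $C_\delta\ep^k$, by Lemma \ref{off} with $j\ge\max(k,\kappa)$. Letting $t\to t_1$ proves \eqref{wkb}, and (ii) follows.

\medskip
(iii) Let $(x_1,t_1)$ be in the band. Then $t_1\ge\frac12$ and $B(x_1,\varrho)\times[0,t_1]\subset\mathcal R$, so Lemma \ref{reg} applies thanks to \eqref{wkb}. Interpolating on $B(x_1,\varrho/2)$ at time $t_1$, we get
\[
\|v-V_k\|_{C^4}\le C_\delta\|v-V_k\|_{C^0}^{1/5}\|v-V_k\|_{C^5}^{4/5}\le C_\delta\ep^{(k-4k_0)/5}=C_\delta\ep .
\]
Hence $|D^j(g-h)|\le C_\delta\ep$ for $j\le4$.

In the band, we also have $\|M-I\|\le C_\delta\ep$. By \eqref{g0} and \eqref{geom}, $|\nabla g_0|^2\le1.21|x|^2\le5.5h$, which gives $N_1\le3$. By \eqref{g0} again, $\|E\|\le\frac19+C_\delta\ep\le\frac18$, hence $\|H^{-1}-I\|\le\frac18$. Finally, $N_3,N_4\le Cg^{1/2}+C_\delta\ep\le\frac12g^{1/4}$ if $\delta$, then $\ep$, are small. $\blacksquare$

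\subsection{Dynamics in the core}\label{s33}

\textit{Proof of Lemma \ref{in}}: By Lemma \ref{out}, \eqref{B} and \eqref{gt} hold on all of $\Core_{20}$ for $t<t_*$. Fix $(x_1,t_1)$ in the core, and consider the function $G$ attached to it.

We have $g_1\le1.1\delta$, and $|x_1|\le2.2\sqrt\delta$ by \eqref{geom}. If $|y|\le1$ and $-3\le s\le0$, then $|x-x_1|^2\le g_1+C\ep$, so that $|x|\le3.3\sqrt\delta$. Consequently,
\[
h(x,t)\le\delta+3g_1+0.55|x|^2\le11\delta .
\]
All these points therefore belong to $\Core_{20}$.

\medskip
\noindent\textit{Step 1: The gradient.} Suppose that $N_1>3$. Put $\psi(\rho)=G(\rho e,0)$ for $0\le\rho\le1$, where $e=-\nabla G(0,0)/N_1$. At points where $\psi\le1$, \eqref{B} and \eqref{comp} give
\[
D^2g\le2M(x,g)^{-1}\le2M(x,g_1)^{-1}\le3M_1^{-1},
\]
hence $\psi''\le3$. Since $\psi'(0)<-3$, the function $\psi$ decreases on all of $[0,1]$, and $\psi(1)\le1-3+\frac32<0$. This contradicts $g>0$.

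\medskip
\noindent\textit{Step 2: Derivatives of order $j=3,4$.} We work in $Z=\{|y|\le\frac1{50},\ -3\le s\le0\}$. By \eqref{gt}, $|G(0,s)-(1-s)|\le C\ep$. As long as $\frac12\le G\le5$, \eqref{B} and \eqref{comp} give $|\nabla\sqrt G|\le2.1$. It follows that
\[
0.9\le G\le4.3\ \mbox{ on }Z,\qquad G\ge3.8\ \mbox{ on }Z\cap\{s=-3\}.
\]
Using \eqref{B} and \eqref{comp} once more, all space derivatives of $G$ of order at most $4$ are bounded by $C$ on $Z$. For $s=-3$, we have $\omega(g_1G)\le G^{1/4}\omega_1$, and so
\begin{equation}\label{gain}
|D^jG|\le(1+C\ep)G^{1-j/2}\omega(g_1G)\le(1+C\ep)G^{-1/4}\omega_1\le\tfrac34\omega_1 .
\end{equation}

We now propagate this bound. Let
\[
\mathcal P=\pa_s-\tr(\tilde aD^2)-\Big(\tilde b-2\kappa\frac{\tilde a\nabla G}G\Big)\cdot\nabla .
\]
For $\alpha\in\{1,\dots,N\}^j$, write $\pa^\alpha=\pa_{\alpha_1}\cdots\pa_{\alpha_j}$, and let $\alpha^i$ be $\alpha$ with its $i$-th entry removed. Differentiating \eqref{eqG}, we get
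\[
\mathcal P\,\pa^\alpha G=\sum_{i=1}^j\tr\big(\pa_{\alpha_i}\tilde a\;D^2\pa^{\alpha^i}G\big)+R_\alpha .
\]
Each term of $R_\alpha$ involves derivatives of $G$ of order at most $j$, and contains one factor $\tilde a$ or $\tilde b$, possibly differentiated. So $|R_\alpha|\le C\nu_1$ by \eqref{coef}.

Put $\Gamma=\sum_\alpha|\tilde\sigma^T\nabla\pa^\alpha G|^2$. For a symmetric matrix $S$, we have $\tr(\pa_l\tilde a\,S)=2\tr(\pa_l\tilde\sigma\,\tilde\sigma^TS)$. Hence the sum over $i$ is bounded by $C\nu_1^{1/2}\Gamma^{1/2}$, and
\[
\mathcal P|D^jG|^2\le-2\Gamma+C\nu_1^{1/2}\Gamma^{1/2}+C\nu_1\le C\nu_1\quad\mbox{on }Z .
\]
We compare $|D^jG|^2$ with
\[
\tfrac9{16}\omega_1^2+C_1|y|^2+C_2\nu_1(s+3).
\]
By \eqref{gain}, this function dominates $|D^jG|^2$ on the parabolic boundary of $Z$ if $C_1$ is large. The spatial coefficients of $\mathcal P$ are bounded by $C\nu_1$, so it is a supersolution of the last inequality if $C_2$ is large. The weak maximum principle, which requires only $\tilde a\ge0$, gives
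\[
N_j^2\le\tfrac9{16}\omega_1^2+C\nu_1\le\big(\tfrac9{16}+C\ep^{1/2}\big)\omega_1^2\le\big(\tfrac45\omega_1\big)^2 .
\]

\noindent\textit{Step 3: Proof of \eqref{grad}.} Differentiating \eqref{eqG} once gives $|\pa_s\nabla G(0,0)|\le C\nu_1$. This means that
\[
|M^{1/2}\pa_t\nabla g|\le C\nu(g)g^{-1/2}\quad\mbox{in the core}.
\]
Fix $x$, and let $M(t')$ and $g(t')$ denote the values at time $t'$. As time increases, $M$ increases and $\nu(g)$ decreases. Therefore
\begin{align*}
|M(t')^{1/2}\nabla g(t')|&\le|M(t)^{1/2}\nabla g(t)|+C\nu(g(t'))\int_{t'}^tg^{-1/2}\\
&\le4g(t)^{1/2}+C\nu(g(t'))g(t')^{1/2},
\end{align*}
where we used \eqref{gt}. This is \eqref{grad}.

\medskip
\noindent\textit{Step 4: The Hessian.} We differentiate \eqref{eqG} twice at $(0,0)$. By \eqref{B} and \eqref{coef}, the two linear terms contribute $O(\nu_1\omega_1)$. In the last term, either both derivatives fall on the two gradients, one on each, or a factor $\nabla G$ remains. Thus
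\[
\pa_sD^2G(0,0)=-2\kappa H\tilde a(0)H+O\big(\nu_1(\omega_1+N_1)\big).
\]
The left-hand side equals $g_1M_1^{1/2}\pa_tD^2g\,M_1^{1/2}$, and $(D^2g)^{-1}=M_1^{1/2}H^{-1}M_1^{1/2}$. So, at every point of the core,
\[
\pa_t(D^2g)^{-1}=\frac{2\kappa\ep}ga+\frac1gM^{1/2}\,O\big(\nu(\omega+N_1)\big)\,M^{1/2}.
\]
On the other hand, $\pa_t[M(x,g)]=-2\kappa\ep a\,\pa_tg/g$. By \eqref{gt} and \eqref{aM}, the main terms cancel, and
\[
-C\frac{\nu(\omega+N_1)}gM\le\pa_tE\le C\frac{\nu(\omega+N_1)}gM .
\]
We integrate from $t'$ to $t$, bounding $M$ by its value at time $t$. We use \eqref{grad} for $N_1$, and take $\gamma=g$ as the variable of integration. With $\gamma_0=g(x,t)$ and $\gamma'=g(x,t')$, the left-hand side of \eqref{ric} is at most
\[
C\int_{\gamma_0}^{\gamma'}\nu(\gamma)\Big(\gamma^{1/4}+\nu(\gamma)^{1/4}+\Big(\frac{\gamma_0}\gamma\Big)^{1/2}\Big)\frac{d\gamma}\gamma
\le C\nu(\gamma')+C\int_{\ell(\gamma')}^\infty\frac{d\ell}{(\ep^{-1}+\ell)^{5/4}}\le C\nu(\gamma')^{1/4}.
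\]
This proves \eqref{ric}.

Finally, take for $t'$ the time when $h(x,t')=\delta$. Then $\|E(x,t')\|\le\frac18$ by Lemma \ref{out}. Since $M\ge I$, \eqref{ric} gives $\|H^{-1}-I\|\le\frac18+C\ep^{1/4}\le\frac14$. $\blacksquare$

\section{Asymptotic behavior of $u(t)$}\label{s4}

We fix $\delta$, and constants may now depend on it. By Proposition \ref{trap}, Lemmas \ref{out} and \ref{in} hold with $t_*=T$. We put $\tau=T-t$. Limits as $\tau\to0$ are taken with $\ep$ fixed.

\medskip
\noindent\textit{Proof of Theorem \ref{th1}}:

\medskip
(i) The set $\mathcal D=\{|x|\le r:\ g_0(x)\le T+\delta/2\}$ is compact and convex. By \eqref{A} and Lemma \ref{out}(i), $v$ is bounded for $x\notin\mathcal D$. If $x\in\mathcal D$ and $\tau\le\delta/2$, then $(x,t)$ is in the core. By \eqref{B} and \eqref{gt}, $g(\cdot,t)$ converges uniformly on $\mathcal D$ to a convex function $g^*\ge0$, and
\begin{equation}\label{gstar}
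g^*(x)+\tau/2\le g(x,t)\le g^*(x)+2\tau .
\end{equation}
Since $T<\infty$, $v$ is unbounded, so $g^*$ vanishes at some $\hat x\in\mathcal D$. As $|g-h|\le C\ep$, we have
\[
1\le g_0(\hat x)\le T+C\ep\le1+C\ep .
\]
Hence $T=1+O(\ep)$, $|\hat x|^2\le C\ep$, and $\hat x$ is interior to $\mathcal D$. From \eqref{gt} and \eqref{grad}, we get
\begin{equation}\label{center}
g(\hat x,t)\sim\tau\quad\mbox{and}\quad N_1(\hat x,t)\to0\quad\mbox{as }\tau\to0 .
\end{equation}

Put $\xi=x-\hat x$. By \eqref{B} and \eqref{gstar}, $cI/|\log\tau|\le D^2g\le2I$ on $\mathcal D$ for small $\tau$. Also $|\nabla g(\hat x,t)|\le C\sqrt\tau$. Taylor's formula at $\hat x$ gives
\begin{equation}\label{upper}
g(x,t)\le C(\tau+|\xi|^2).
\end{equation}
Used at the time when $\tau=|\xi|^3$, together with \eqref{gstar}, it also gives for small $\xi\neq0$
\begin{equation}\label{lower}
g^*(x)\ge c\frac{|\xi|^2}{|\log|\xi||}-C|\xi|^{5/2}\ge\frac c2\,\frac{|\xi|^2}{|\log|\xi||}.
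\end{equation}
Since $g^*$ is convex, $\hat x$ is its only zero. This proves (i).

\medskip
(ii) Introduce
\[
\Lambda=|\log(\tau+|\xi|^2)|,\qquad\hat a=a(\hat x),\qquad\hat M=I+2\kappa\ep\Lambda\hat a,
\]
and let $\Pi$ be the orthogonal projection on $\ker\hat a$. By \eqref{gstar}, \eqref{upper} and \eqref{lower}, $\ell(g)\sim\Lambda$ as $(x,t)\to(\hat x,T)$. Since $\Lambda\|a(x)-\hat a\|\to0$, we obtain
\begin{equation}\label{Mhat}
\hat M^{-1/2}M(x,g)\hat M^{-1/2}\to I,\qquad\hat M^{-1/2}\to\Pi .
\end{equation}

At $x=\hat x$, $M$ is the identity on $\ker\hat a$. So \eqref{ric} shows that $\Pi E(\hat x,t)\Pi$ has a limit $E^*$, and that
\begin{equation}\label{Estar}
\|E^*-\Pi E(\hat x,t')\Pi\|\le C\nu(g(\hat x,t'))^{1/4}\quad\mbox{whenever }(\hat x,t')\in\Core_1 .
\end{equation}
When $h(\hat x,t')=\delta$, Lemma \ref{out}(iii) gives $\|E(\hat x,t')\|\le C|\hat x|+C\ep$. Therefore $\|E^*\|\le C\ep^{1/4}$.

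Now fix $t'$ close to $T$. By \eqref{ric}, \eqref{Mhat} and the continuity of $E(\cdot,t')$,
\[
\limsup_{(x,t)\to(\hat x,T)}\big\|\hat M^{-1/2}E(x,t)\hat M^{-1/2}-\Pi E(\hat x,t')\Pi\big\|\le C\nu(g(\hat x,t'))^{1/4}.
\]
Letting $t'\to T$, and recalling that $(D^2g)^{-1}=M+E$, we conclude that
\begin{equation}\label{hess}
\hat M^{1/2}D^2g(x,t)\hat M^{1/2}\to S:=(I+E^*)^{-1}\quad\mbox{as }(x,t)\to(\hat x,T).
\end{equation}
The matrix $S$ is the identity on $\Hor_{\hat x}$ and preserves $\ker\hat a$.

Put $\zeta=\hat M^{-1/2}\xi$, and write
\[
g(x,t)=g(\hat x,t)+\nabla g(\hat x,t)\cdot\xi+\int_0^1(1-\mu)\big\langle\hat M^{1/2}D^2g(\hat x+\mu\xi,t)\hat M^{1/2}\zeta,\zeta\big\rangle\,d\mu ,
\]
where $\hat M$ is evaluated at $(x,t)$. By \eqref{upper}, we have $M(\cdot,g)\ge c\hat M$ on the segment $[\hat x,x]$. By \eqref{B}, the matrix in the integral is thus bounded, and by \eqref{center}, the linear term is $o(\sqrt\tau|\zeta|)$. For fixed $\mu>0$, replacing $\xi$ by $\mu\xi$ changes $\Lambda$ by a bounded amount, so the matrix in the integral tends to $S$ by \eqref{hess}. Dominated convergence yields
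\begin{equation}\label{gprof}
g(x,t)\sim\tau+\tfrac12\langle S\zeta,\zeta\rangle\sim\tau+\frac{|\xi_h|_{\hat x}^2}{4\kappa\ep\Lambda}+\tfrac12\langle S\Pi\xi,\Pi\xi\rangle .
\end{equation}
Recall that $u^{1-p}=(p-1)\ep g$, and that the time to blow-up for $u$ is $\ep\tau$. So \eqref{gprof} is \eqref{profile}, with
\[
Q(\xi)=\tfrac\ep2\langle S\Pi\xi,\Pi\xi\rangle .
\]
Estimate \eqref{Qest} follows from $S=I+O(\ep^{1/4})$ and $-(p-1)D^2\phi(0)=I$.

\medskip
(iii) The final profile is obtained by letting $t\to T$ in \eqref{gprof}. For the first statement, we evaluate \eqref{eqg} at $\hat x$. We have
\[
\ep\Lambda\hat M^{-1/2}\hat a\hat M^{-1/2}\to\frac{I-\Pi}{2\kappa},
\]
so that $\Lambda\ep\tr(\hat aD^2g)\to\dim\Hor_{\hat x}/(2\kappa)$ by \eqref{hess}. The drift term is $O(\sqrt\tau)$. The gradient term is $O(\nu N_1^2)=o(1/\Lambda)$, by \eqref{aM} and \eqref{center}. Integrating from $t$ to $T$, we find
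\[
g(\hat x,t)=\tau\Big(1-\frac{\dim\Hor_{\hat x}+o(1)}{2\kappa|\log\tau|}\Big),
\]
which is the desired expansion.

\medskip
(iv) Let $v_n(0)\to v(0)$ in $L^\infty$, within the ball defined in \eqref{eqv}. Then $\liminf T_n\ge T$, and $v_n\to v$ uniformly on $\Omega\times[0,t]$ for each $t<T$. For $t$ close to $T$, \eqref{gstar} gives
\[
T_n-t\le2g_n(\hat x,t)\to2g(\hat x,t)\le4(T-t).
\]
Hence $T_n\to T$. Similarly, $g_n(\hat x_n,t)\le2(T_n-t)$. Any limit point $x'$ of $(\hat x_n)$ therefore satisfies $g(x',t)\le2(T-t)$ for all $t$ close to $T$, so $x'=\hat x$.

Suppose finally that $\hat x_n=\hat x$ for all $n$. By Lemma \ref{reg} and interpolation, $E_n(\hat x,t')\to E(\hat x,t')$ for each $t'$ close to $T$. Since \eqref{Estar} is uniform in $n$, we get $E_n^*\to E^*$, and so $Q_n\to Q$. $\blacksquare$

\bigskip
\noindent\textit{Proof of Theorem \ref{th2}}: Let $\mathcal Q$ be the space of quadratic forms on $\R^N/\Hor_{x_0}$. Let $\mathcal B\subset\mathcal Q$ be a closed ball centered at $Q_0$ and consisting of positive definite forms. Let $\pi$ be the orthogonal projection on $\Hor_{x_0}$. Take a cut-off $0\le\chi\le1$ with small support, equal to $1$ near $0$. For $(z,R)\in\mathcal K=\overline{B_{\rho_0}}\times\mathcal B$, with $\rho_0$ small, define
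\[
\phi_{z,R}(x_0+z+\xi)=\chi(\xi)\exp\big(-\tfrac12|\pi\xi|^2-R(\xi)\big).
\]
This function satisfies \eqref{phi} at the point $x_0+z$.

The constants in the proof of Theorem \ref{th1} depend on $\phi$ only through $D^2\phi$ at the maximum, the numbers $r$ and $\sup_{|x|\ge r/2}|\phi|$, and finitely many derivatives of $\phi$. They depend on $L$ only through its restriction to a fixed compact neighborhood of $x_0$. They can therefore be chosen uniformly on $\mathcal K$.

For large $\lambda$, the solution with data $\lambda\phi_{z,R}$ thus has a single blow-up point $\hat x(z,R)$. This point depends continuously on $(z,R)$, and
\[
|\hat x(z,R)-x_0-z|\le C\lambda^{-\frac{p-1}2}.
\]
On the closed set $\mathcal K_0=\{\hat x=x_0\}$, the map $\Psi=\lambda^{p-1}Q-R$ takes its values in $\mathcal Q$ and is continuous by (iv). By \eqref{Qest}, $\|\Psi\|\le C\lambda^{-(p-1)/4}$ there. Using Tietze's theorem, we extend $\Psi$ continuously to $\mathcal K$, with a bound of the same order. For large $\lambda$, the continuous map
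\[
(z,R)\mapsto\big(x_0+z-\hat x(z,R),\ Q_0-\Psi(z,R)\big)
\]
sends $\mathcal K$ into itself. By Brouwer's theorem, it has a fixed point. At that point $\hat x=x_0$, so the point belongs to $\mathcal K_0$, and $\lambda^{p-1}Q=R+\Psi=Q_0$. Taking $\lambda^{1-p}=\theta$ ends the proof. $\blacksquare$

\end{document}
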